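# Shafarevich morphisms and rational curves on surfaces in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective surface in characteristic $p$, and let $\mathcal L$ be a semisimple arithmetic $\ell$-adic local system on $X$. We prove that, unless $\mathcal L$ has finite monodromy along a fibration, it has finite monodromy on only finitely many curves. In that case $X$ contains only finitely many rational and elliptic curves. Over $\overline{\mathbb F}_p$, the Shafarevich morphism of $\mathcal L$ exists on the open Newton stratum. In contrast with characteristic zero, it need not exist on $X$, or on any alteration of $X$. We also prove the finiteness statement for divisors on arbitrary normal varieties over finite fields.

## Introduction

Let $\mathcal L$ be a local system on a variety $X$. We call a variety $Y$ with a morphism to $X$ *$\mathcal L$-finite* if the pull-back of $\mathcal L$ to the normalization of $Y$ has finite monodromy. Over the complex numbers, the $\mathcal L$-finite subvarieties are described by the following result.

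**Theorem (Katzarkov–Ramachandran [KR], Eyssidieux [E]; in this form [B], [DY]).** *Let $\mathcal L$ be a semisimple local system on a smooth projective complex variety $X$. There is a morphism from $X$ to a normal projective variety which contracts a subvariety to a point if and only if that subvariety is $\mathcal L$-finite.*

This is the *Shafarevich morphism* of $\mathcal L$. If $X$ is a surface, it follows that the $\mathcal L$-finite curves either cover $X$ or are finite in number. When the monodromy group is semisimple, the second alternative gives the finiteness of rational and elliptic curves predicted by Lang's conjecture; see [Y] and [CCE] for stronger results.

These results rest on harmonic maps. The algebraic construction of Kollár [Ko] gives only a rational map, which has the required property outside a countable union of proper subvarieties. It does not bound the number of exceptional curves, and over $\overline{\mathbb F}_p$ such a union may contain every closed point. We determine what happens for surfaces in characteristic $p$.

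**Definition.** Let $X$ be a smooth projective variety over an algebraically closed field $K$ of characteristic $p$, and let $\ell\neq p$. A lisse $\overline{\mathbb Q}_\ell$-sheaf $\mathcal L$ on $X$ is *arithmetic* if $X$ is a geometric generic fibre of a smooth projective family $\mathcal X_0\to S_0$, with $S_0$ a smooth variety over a finite field, and $\mathcal L$ is the restriction of a lisse sheaf on $\mathcal X_0$.

The cohomology of any smooth projective family over $X$ is arithmetic. For $K=\overline{\mathbb F}_p$, the condition says that $\mathcal L$ is defined over a finite field.

**Main Theorem.** *Let $X$ be a smooth projective surface over an algebraically closed field $K$ of characteristic $p$. Let $\mathcal L$ be a semisimple arithmetic lisse $\overline{\mathbb Q}_\ell$-sheaf on $X$ with infinite monodromy.*

1. *Either $X$ contains only finitely many $\mathcal L$-finite curves, or there is a morphism from $X$ onto a curve which contracts every $\mathcal L$-finite curve and whose general fibre is $\mathcal L$-finite. In the first case, $X$ contains only finitely many curves of geometric genus $0$ or $1$.*
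2. *Suppose $K=\overline{\mathbb F}_p$, and let $X^{\rm gen}\subset X$ be the open Newton stratum of §2. There is a proper morphism from $X^{\rm gen}$ onto a normal quasi-projective variety which contracts exactly the $\mathcal L$-finite curves of $X^{\rm gen}$.*
3. *For every $p$ there is such a pair $(X,\mathcal L)$ over $\overline{\mathbb F}_p$ whose $\mathcal L$-finite curves are finitely many rational curves, with union the support of an ample divisor. If $X'$ is any normal projective surface mapping onto this $X$, then every morphism from $X'$ to a variety which contracts all $\mathcal L$-finite curves is constant.*

Over a finite field, the first assertion of (1) needs neither properness nor tameness, and it holds for divisors in every dimension.

**Theorem (open varieties).** *Let $X_0$ be a normal, geometrically connected variety over $\mathbb F_q$, and put $X=X_0\otimes\overline{\mathbb F}_q$. Let $\mathcal L$ be a semisimple lisse $\overline{\mathbb Q}_\ell$-sheaf on $X_0$ with infinite monodromy on $X$. Then either $X$ has only finitely many $\mathcal L$-finite prime divisors, or some dense open $X^\circ\subset X$ has a dominant morphism to a curve which contracts exactly the $\mathcal L$-finite subvarieties of $X^\circ$.*

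We do not know whether the analogous statement holds for subvarieties of higher codimension.

The closest earlier results concern abelian schemes, where Oort's almost-product structure on Newton strata [O] describes the subvarieties in question inside a moduli space. No such space is available for a general $\mathcal L$. We use instead the crystalline companions of $\mathcal L$ at all $p$-adic places at once. The link between constant Newton polygons and finite monodromy comes from Koshikawa [Kos] and Tsuzuki [Ts]. The surfaces in (3) are quaternionic Shimura surfaces, whose supersingular loci were described in [TX] and [LT], following [BG].

The Main Theorem is proved in §4, using proposition 2 of §1 and corollary 7 of §2. The theorem on open varieties is proved in §3.

## §1. Frobenius Eigenvalues

Varieties and curves are irreducible. Put $k=\overline{\mathbb F}_p$. A subscript $0$ marks an object over a finite field $\mathbb F_q$, and dropping it means base change to $k$. We enlarge $\mathbb F_q$ whenever convenient.

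A dominant morphism of normal varieties induces a map of fundamental groups with open image. Hence, if $Y'\to Y$ is dominant, $Y'$ is $\mathcal L$-finite if and only if $Y$ is.

Let $\mathcal F$ be a lisse $\overline{\mathbb Q}_\ell$-sheaf of rank $r$ on $Y_0$. Let $y\in Y(k)$ be rational over $\mathbb F_{p^d}\supset\mathbb F_q$, and let $\alpha_1,\dots,\alpha_r$ be the eigenvalues on $\mathcal F_y$ of the Frobenius of that field. Define the multiset
$$e_{\mathcal F}(y)=\{\alpha_1\otimes\tfrac1d,\ \dots,\ \alpha_r\otimes\tfrac1d\}\quad\text{in}\quad \overline{\mathbb Q}_\ell^{\times}\otimes_{\mathbb Z}\mathbb Q .$$
It does not depend on $d$, and it commutes with pull-back. We write $e$ when the sheaf is understood.

**Lemma 1.** *Let $\mathcal F,\mathcal G$ be lisse sheaves on a normal variety $Y_0$, with $e_{\mathcal F}=e_{\mathcal G}$ on a dense open subset. Then there is $M\ge1$ such that, for every $g\in\pi_1(Y_0)$, the element $g^M$ has the same characteristic polynomial on $\mathcal F$ and on $\mathcal G$. In particular $e_{\mathcal F}=e_{\mathcal G}$ everywhere.*

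*Proof of Lemma 1.* A finite extension of $\mathbb Q_\ell$ has finitely many extensions of bounded degree. So all eigenvalues of all elements of $\pi_1(Y_0)$ on the two sheaves lie in one finite extension of $\mathbb Q_\ell$. Let $M$ be its number of roots of unity.

At a closed point of the given open subset, the Frobenius eigenvalues on $\mathcal F$ and $\mathcal G$ agree up to roots of unity, so their $M$-th powers agree. These Frobenius classes are dense in $\pi_1(Y_0)$ by Chebotarev's theorem. ∎

**Proposition 2.** *Let $\mathcal F$ be a lisse sheaf on a variety $Y_0$.*

*(i) If $Y$ is $\mathcal F$-finite, then $e$ is constant on $Y(k)$.*

*(ii) If $\mathcal F$ is pure and $e$ is constant on a dense open subset, then $Y$ is $\mathcal F$-finite.*

*Proof of Proposition 2.* We may replace $Y_0$ by its normalization.

(i) Let $y,y'$ be two points, which we may assume rational over $\mathbb F_q$. Let $g,g'$ be their Frobenius elements in the image of $\pi_1(Y_0)$. They agree modulo the geometric monodromy group, which is a finite normal subgroup, say of order $m$. Some power $g^a$ centralizes that subgroup. Then $g'^{\,am}=g^{am}$, so $e(y)=e(y')$.

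(ii) Choose a rational point $y$ of the open subset. Apply lemma 1 with $\mathcal G$ the geometrically constant sheaf with stalk $\mathcal F_y$. It shows that $g^M$ is unipotent on $\mathcal F$ for all $g\in\pi_1(Y)$, and hence for all $g$ in the Zariski closure of the image of $\pi_1(Y)$. That closure is reductive by [D1, 3.4.1(iii)]. Its maximal torus is trivial, so it is finite. ∎

Call a lisse sheaf on a normal variety $Y_0$ *normalized* if it is a direct sum of irreducible sheaves whose determinants have finite order. By [D1, 1.3.4], an irreducible sheaf becomes normalized after a twist by a geometrically constant sheaf of rank one. Such a twist does not change the sheaf on $Y$.

**Lemma 3.** *Let $\mathcal F$ be a lisse sheaf on a normal variety $Y_0$.*

*(i) If $Y_0'\to Y_0$ is a dominant morphism of normal varieties, then $\mathcal F$ is normalized if and only if its pull-back is.*

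*(ii) If $\mathcal F$ is normalized, its Frobenius characteristic polynomials have coefficients in one number field. Their roots have absolute value $1$ at every place not dividing $p$, including the archimedean places.*

*(iii) If $\mathcal F$ is normalized, every smooth projective curve of genus at most $1$ mapping to $Y$ is $\mathcal F$-finite.*

*Proof of Lemma 3.* (i) By [C, Proposition 1(ii)], the arithmetic monodromy group of an irreducible normalized sheaf has semisimple identity component. The same then holds for direct sums. Conversely, a group with semisimple identity component has only semisimple representations, and its characters have finite order. So $\mathcal F$ is normalized exactly when this identity component is semisimple. Passing to an open subgroup of $\pi_1(Y_0)$ does not change the identity component.

(ii) This is [L, Proposition VII.7] together with [D2, Théorèmes 1.6 and 3.1].

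(iii) By (ii) the pull-back to the curve is pure. So its geometric monodromy group has semisimple identity component, by [D1, 3.4.1(iii) and 1.3.9]. This group is also abelian, and hence finite. ∎

## §2. Newton Polygons

Let $\overline{\mathbb Q}$ be the algebraic closure of $\mathbb Q$ in $\overline{\mathbb Q}_\ell$, and let $v$ run over its valuations with $v(p)=1$. If $\mathcal F$ is normalized, then
$$\nu_v(y)=v(e_{\mathcal F}(y))$$
is a multiset of rational numbers. These are the slopes of the Newton polygon of $\mathcal F$ at $y$ and $v$.

**Theorem 4 (T. Abe [A]; K. Kedlaya [Ke2]).** *Let $Y_0$ be smooth, let $\mathcal F$ be an irreducible normalized sheaf on $Y_0$, and fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. There is an overconvergent $F$-isocrystal on $Y_0$, with coefficients in $\overline{\mathbb Q}_p$, which has the same Frobenius characteristic polynomial as $\mathcal F$ at every closed point. If $Y_0$ is a curve, this $F$-isocrystal is irreducible.*

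The case of curves is Abe's. The higher-dimensional case is used only in corollary 5.

We also use two theorems of Grothendieck and Katz on a convergent $F$-isocrystal over a smooth variety ([Ka]; see also [Ke1, §§3–4]).

- **Specialization.** The set where the Newton polygon takes its generic value is open. At every other point the polygon lies on or above the generic one, with the same endpoints.
- **Slope filtration.** If the Newton polygon is constant, there is a canonical filtration by convergent sub-$F$-isocrystals whose graded pieces each have a single slope.

Both extend to coefficients in $\overline{\mathbb Q}_p$, by descending to a finite extension of $\mathbb Q_p$ and restricting scalars.

**Corollary 5.** *Let $\mathcal F$ be normalized on a smooth variety $Y_0$. There is a dense open subset $Y^{\rm gen}\subset Y$ such that the function $y\mapsto(\nu_v(y))_v$ is constant on $Y^{\rm gen}(k)$, and takes this value nowhere else.*

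*Proof of Corollary 5.* By lemma 3(ii), $\nu_v$ depends only on the restriction of $v$ to a fixed number field. So only finitely many $v$ need be considered. For each of them, apply the specialization theorem to the direct sum of the $F$-isocrystals attached to the summands of $\mathcal F$. Then intersect the resulting open sets. ∎

We call $Y^{\rm gen}$ the *open Newton stratum*. For a semisimple sheaf, we define it after normalizing the irreducible summands.

**Proposition 6.** *Let $\mathcal F$ be normalized on a smooth variety $Y_0$. Then $e$ is constant on every complete subvariety of $Y^{\rm gen}$. Such a subvariety is therefore $\mathcal F$-finite.*

*Proof of Proposition 6.* Any two points of a complete variety lie on a complete curve in it. So it suffices to treat a smooth projective curve $C_0$ mapping to $Y^{\rm gen}$.

Twist the irreducible constituents of the pull-back of $\mathcal F$ to $C_0$ into normalized sheaves $\mathcal F_1,\dots,\mathcal F_s$. The twisting constants are algebraic numbers, because a power of each is a monomial in Frobenius eigenvalues of $\mathcal F$.

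Fix $v$. At each point of $C$, the slopes of $\mathcal F$ are those of the $\mathcal F_j$, shifted by constants. Consider the sum of the squares of the shifted slopes of $\mathcal F_j$. By the specialization theorem and strict convexity, it is everywhere at most its generic value, with equality only where the polygon of $\mathcal F_j$ is generic. The total over $j$ is constant on $C$. Hence each $\mathcal F_j$ has constant Newton polygon.

Let $M_j$ be the irreducible $F$-isocrystal attached to $\mathcal F_j$ and $v$. Since $C_0$ is proper, convergent and overconvergent $F$-isocrystals on it are the same. The slope filtration of $M_j$ is therefore trivial, so $M_j$ has a single slope. This slope is $0$, because $\det\mathcal F_j$ has finite order.

This holds for every $v$. Together with lemma 3(ii), it shows that each Frobenius eigenvalue of $\mathcal F_j$ has absolute value $1$ at all places. By Kronecker's theorem it is a root of unity; this last step is the argument of [Kos]. Thus $e_{\mathcal F}$ is constant on $C$.

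The final assertion follows from proposition 2(ii). ∎

**Corollary 7.** *With the same hypotheses, let $Z\subset Y$ be a complete subvariety which meets $Y^{\rm gen}$. Then $Z$ is $\mathcal F$-finite if and only if $Z\subset Y^{\rm gen}$.*

*Proof of Corollary 7.* If $Z$ is $\mathcal F$-finite, every $\nu_v$ is constant on $Z$ by proposition 2(i). So $Z\subset Y^{\rm gen}$ by corollary 5. The converse is proposition 6. ∎

## §3. Open Varieties

To use corollary 7 on an open variety, we first arrange that the $\mathcal L$-finite subvarieties are complete.

**Proposition 8.** *Let $\mathcal L$ be normalized on a normal variety $X_0$. After enlarging $\mathbb F_q$, there are an alteration $X_0'\to X_0$ and open immersions $X_0'\subset U_0\subset\overline X_0$, with $\overline X_0$ smooth and projective, such that:*

*(a) the pull-back of $\mathcal L$ extends to a normalized lisse sheaf on $U_0$;*

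*(b) the closure in $\overline X$ of every $\mathcal L$-finite subvariety of $X'$ lies in $U$.*

*Proof of Proposition 8.* Pass to a finite étale cover on which a stable lattice of $\mathcal L$ is trivial modulo $\ell^2$. By [dJ, Theorem 4.1], this cover has an alteration $X_0'$ which is the complement of a strict normal crossings divisor $D$ in a smooth projective variety $\overline X_0$. The monodromy on $X_0'$ is pro-$\ell$, hence tame along $D$.

Let $D'$ be the union of those components of $D$ along which $\mathcal L$ is ramified, and put $U=\overline X-D'$. Then (a) follows from purity of the branch locus and lemma 3(i).

Let $x\in D'$, which we may assume rational, and let $m$ be the number of components of $D$ through $x$. Let $\Pi_x$ be the tame fundamental group of the complement of $D$ in the henselization at $x$. By Abhyankar's lemma, $\Pi_x$ is an extension of $\operatorname{Gal}(k/\mathbb F_q)$ by
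$$I=\prod_{\ell'\ne p}\mathbb Z_{\ell'}(1)^m .$$
The group $I$ acts quasi-unipotently on $\mathcal L$. It acts trivially modulo $\ell^2$, so it acts unipotently. Let $N_1,\dots,N_m$ be the logarithms of its generators. They are not all zero, since $x\in D'$.

As $I$ is normal and acts unipotently, it acts trivially on the semisimplification of the representation of $\Pi_x$. So all lifts of Frobenius to $\Pi_x$ have the same eigenvalues.

Now let $(C,c)\to(\overline X,x)$ be a smooth pointed curve whose image meets $X'$. Its local monodromy at $c$ has logarithm $N=\sum a_iN_i$, where the $a_i\ge1$ are its intersection multiplicities with the components of $D$. The sheaf is pure of weight $0$, so by [D1, 1.8.4] the $j$-th graded piece of the monodromy filtration of $N$ has weight $j$. Thus $N=0$ if and only if the eigenvalues just mentioned all have weight $0$.

This condition does not involve $C$. Using étale coordinates at $x$, we can choose a curve with $\sum a_iN_i\neq0$. Hence $N\ne0$ for every such curve, and none of them is $\mathcal L$-finite.

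Suppose the closure of an $\mathcal L$-finite subvariety $Y\subset X'$ contained $x$. Choose a curve in $Y$ whose closure passes through $x$. It is $\mathcal L$-finite by proposition 2, a contradiction. This proves (b). ∎

*Proof of the theorem on open varieties.* We may assume $\mathcal L$ normalized. Suppose that $X$ has infinitely many $\mathcal L$-finite prime divisors. Take $X'\subset U\subset\overline X$ as in proposition 8, and put $J=\overline X-U^{\rm gen}$.

Each $\mathcal L$-finite prime divisor of $X$ is the image of one of $X'$. Taking closures gives infinitely many $\mathcal L$-finite prime divisors $Z_i$ of $\overline X$, all contained in $U$. Discard the finitely many which lie in $J$. By corollary 7, the others are disjoint from $J$.

The Néron–Severi group of $\overline X$ is finitely generated, and $\operatorname{Pic}^0(\overline X)(k)$ is a torsion group. So there is a nonconstant rational function $\varphi$ whose divisor is supported on the $Z_i$. It is regular near the projective set $J$, and therefore takes only finitely many values on $J$.

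For every other value $t$, the zero divisor of $\varphi-t$ is contained in $U^{\rm gen}$. By proposition 6, $e$ is constant on each of its components.

It remains to descend to $X$. Let $\Omega$ be the normal closure of $k(X')$ over $k(X)$. Let $V$ be a sufficiently small dense open subset of the normalization of $X$ in $\Omega$. Then each conjugate $\varphi'$ of $\varphi$ is regular on $V$, and $e$ is constant on the irreducible components of its fibres.

Let $B$ be the smooth projective curve whose function field is the algebraic closure of $k(\varphi)$ in $\Omega$. After shrinking $V$, we have a morphism $V\to B$ whose nonempty fibres are irreducible. So $e$ factors through $B(k)$. We claim:

$(*)$ *A subvariety of $V$ is $\mathcal L$-finite if and only if it maps to a point of $B$.*

Subvarieties of fibres are $\mathcal L$-finite by proposition 2(ii). If an $\mathcal L$-finite subvariety dominated $B$, then $e$ would be constant on a dense open subset of $V$. Then $V$, and hence $X$, would be $\mathcal L$-finite, contrary to hypothesis. This proves $(*)$.

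By $(*)$, $\varphi$ is constant on the components of the fibres of each $\varphi'$. So $\varphi$ and $\varphi'$ are algebraically dependent, and $\varphi'\in k(B)$. The minimal polynomial of $\varphi$ over $k(X)$ therefore has its coefficients in $k(X)\cap k(B)$. At least one coefficient $\psi$ is nonconstant.

Choose a dense open $X^\circ\subset X$ on which $\psi$ is regular and whose normalization in $\Omega$ lies in $V$. Every subvariety of $X^\circ$ is the image of a subvariety of this normalization. By $(*)$, it is $\mathcal L$-finite if and only if $\psi$ is constant on it. So $\psi:X^\circ\to\mathbb A^1$ is the required morphism. ∎

## §4. Proof of Main Theorem

Choose a family $\mathcal X_0\to S_0$ as in the definition. Since $\mathcal L$ is semisimple, we may semisimplify its extension to $\mathcal X_0$ and normalize the summands without changing $\mathcal L$. Put $\mathcal J=\mathcal X-\mathcal X^{\rm gen}$, and let $J\subsetneq X$ be its fibre.

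By lemma 3(i), we may replace $S$ by any smooth variety dominating it, with function field inside $K$. The set $\mathcal J$ is then replaced by its inverse image. In this way any finite collection of curves on $X$, together with their normalizations, can be spread out over $S$.

We use the following consequence of Grothendieck's specialization theorem. In a smooth projective family with connected base and fibres, a lisse sheaf which has finite monodromy on one geometric fibre has finite monodromy on all of them. Indeed, after a finite étale cover the monodromy is pro-$\ell$, and specialization is an isomorphism on maximal pro-$\ell$ quotients.

Apply this to the normalization of a curve $Z\subset X$. Corollary 7 and lemma 3(iii), applied to the fibres over general points of $S(k)$, give:

**(A)** If $Z\not\subset J$, then $Z$ is $\mathcal L$-finite if and only if $Z\cap J=\emptyset$.

**(B)** If $Z$ has geometric genus at most $1$, then $Z$ is $\mathcal L$-finite.

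We need three facts about smooth projective surfaces.

- If the intersection matrix of finitely many curves is not negative definite, they support a nonzero effective nef divisor. To see this, take a nonzero combination of nonnegative square and replace its coefficients by their absolute values. This does not decrease the square. Then take a multiple of the positive part of its Zariski decomposition.
- Over $k=\overline{\mathbb F}_p$, a negative definite collection of curves is the exceptional locus of a birational morphism onto a normal projective surface (Artin [Ar, Theorem 2.9]).
- Infinitely many pairwise disjoint curves lie in the fibres of a single morphism, with connected fibres, onto a smooth curve (Bogomolov–Pirutka–Silberstein [BPS], extending work of Totaro).

**Lemma 9.** *The set $J$ supports a nonzero effective nef divisor $D$.*

*Proof of Lemma 9.* Otherwise the curves in $J$, if there are any, have negative definite intersection matrix. Spread out the components of $J$. For a general $s\in S(k)$, the curves in $\mathcal J_s$ then also have negative definite intersection matrix.

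Contract them to obtain a normal projective surface $Y$, in which the image $T$ of $\mathcal J_s$ is finite. Any two points of $Y-T=\mathcal X_s-\mathcal J_s$ lie on a hypersurface section of $Y$ which misses $T$. Such a section is connected, so $e$ is constant on it by proposition 6.

Hence $e$ is constant on $\mathcal X_s-\mathcal J_s$, and $\mathcal X_s$ is $\mathcal L$-finite by proposition 2(ii). Then $X$ is $\mathcal L$-finite as well, contrary to hypothesis. ∎

Let $\mathcal Z$ be the set of curves in $X$ disjoint from $J$. By (A), these are the $\mathcal L$-finite curves not contained in $J$.

**Proof of (1).** If $\mathcal Z$ is finite, there are only finitely many $\mathcal L$-finite curves. By (B), there are then only finitely many curves of geometric genus at most $1$.

Suppose that $\mathcal Z$ is infinite. Its members lie in $D^\perp\subset\operatorname{NS}(X)_{\mathbb R}$. By the Hodge index theorem, $D^\perp$ is negative definite if $D^2>0$. If $D^2=0$, it is negative semidefinite with radical $\mathbb RD$.

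Distinct curves have nonnegative intersection number. In a negative definite space of dimension $r$, a family of nonzero vectors with pairwise nonnegative products has at most $2r$ members. So all but finitely many members of $\mathcal Z$ lie in the radical. Thus $D^2=0$, and these members are numerically proportional to $D$. In particular they are pairwise disjoint.

Let $f:X\to B$ be a morphism with connected fibres which contracts them. As they have square zero, each is the support of a whole fibre. It follows that the fibre class is proportional to $D$, so $f$ contracts every member of $\mathcal Z$. It also follows that $f(J)\neq B$, so $f(J)$ is finite.

Hence $f$ contracts every $\mathcal L$-finite curve. Its general fibre misses $J$, and is $\mathcal L$-finite by (A).

**Proof of (2).** Now $K=k$ and $X^{\rm gen}=X-J$.

Suppose first that every finite subset of $\mathcal Z$ has negative definite intersection matrix. Then $\mathcal Z$ is finite, and Artin's theorem contracts it. The contracted curves miss $J$, so the restriction of the contraction to $X^{\rm gen}$ is proper onto an open subset of the target. By (A) it has the required property.

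Otherwise $\mathcal Z$ supports a nonzero effective nef divisor $D'$. Since $D\cdot D'=0$, the Hodge index theorem shows that $D$ and $D'$ are numerically proportional. Over $k$, numerically trivial line bundles are torsion. So suitable positive multiples of $D$ and $D'$ are linearly equivalent.

These multiples have disjoint supports, and hence span a pencil without base points. Let $f:X\to B$ be its Stein factorization. The supports of $D$ and $D'$ are unions of fibres. As $J$ misses $D'$, the set $f(J)$ is finite. By proposition 6, $e$ is constant on each fibre over $B-f(J)$.

We claim that $e$ is constant on every fibre. Choose a smooth projective curve $\sigma:C\to X$ dominating $B$, and let $Y$ be the normalization of a component of $X\times_BC$. It is finite and surjective over $X$.

Pull $\mathcal L$ back to $Y$ in two ways: through the projection to $X$, and through the projection to $C$ followed by $\sigma$. The two sheaves have the same function $e$ over $B-f(J)$, and hence everywhere by lemma 1. Each component of a fibre of $f$ is the image of a curve in $Y$ lying over a single point of $C$. So $e$ is constant on that component. The fibres are connected, which proves the claim.

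It follows that $X^{\rm gen}=f^{-1}(B-f(J))$, and that every curve contracted by $f$ is $\mathcal L$-finite. A curve dominating $B$ meets both $D$ and $X^{\rm gen}$, so it is not $\mathcal L$-finite by (A). Thus $X^{\rm gen}\to B-f(J)$ is the required morphism.

**Proof of (3).** Let $F$ be a real quadratic field in which $p$ is inert. Let $Q$ be a quaternion division algebra over $F$ which is split at $p$ and at both real places.

Consider the moduli scheme of abelian fourfolds with an action of a maximal order of $Q$, a compatible prime-to-$p$ polarization, and a sufficiently fine prime-to-$p$ level structure [Kot, §5]. It is smooth of relative dimension $2$ over $\mathbb Z_{(p)}$. It is projective because $Q$ is a division algebra, and its Hodge line bundle $\omega$ is ample [La].

Let $X$ be a connected component of its geometric special fibre. Let $\mathcal L$ be the first cohomology of the universal abelian scheme. It is arithmetic and pure, hence semisimple on $X$.

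The non-ordinary locus $Z\subset X$ is the zero set of the Hasse invariant, a section of $\omega^{p-1}$. By [TX] and [LT], $Z$ is the union of two Goren–Oort strata, each a finite disjoint union of projective lines. So $Z$ supports an ample divisor, and its components are $\mathcal L$-finite.

Any other curve meets $Z$, by ampleness, and so contains both ordinary and non-ordinary points. By proposition 2(i) it is not $\mathcal L$-finite. In particular $\mathcal L$ has infinite monodromy, and its $\mathcal L$-finite curves are exactly the components of $Z$.

Finally, let $X'\to X$ be surjective, with $X'$ a normal projective surface. After resolving singularities we may assume $X'$ smooth. The pull-back of the Hasse divisor has positive square, and all its components are $\mathcal L$-finite. But the curves contracted by a nonconstant morphism from $X'$ have negative semidefinite intersection matrix. So a morphism contracting all these components is constant.

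This proves the Main Theorem. ∎

*Remark.* In the example, the components of $Z$ are also exactly the curves whose normalizations have fundamental group with finite image in $\pi_1(X)$. So there is no Shafarevich morphism for the full étale fundamental group either.

Moreover, $Z$ is connected and $\pi_1(Z)\to\pi_1(X)$ is surjective, by the Lefschetz theorem. Thus $\mathcal L$ is trivial on each component of $Z$ but has infinite monodromy on $Z$. Over $\mathbb C$ this is excluded by a theorem of Lasell and Ramachandran [LR], which therefore fails in characteristic $p$.

## References

[A] T. Abe, *Langlands correspondence for isocrystals and the existence of crystalline companions for curves*, J. Amer. Math. Soc. 31 (2018).

[Ar] M. Artin, *Some numerical criteria for contractability of curves on algebraic surfaces*, Amer. J. Math. 84 (1962).

[B] Y. Brunebarbe, *Existence of the Shafarevich morphism for semisimple local systems on quasi-projective varieties*, preprint, 2023.

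[BG] E. Bachmat, E. Goren, *On the non ordinary locus in Hilbert–Blumenthal surfaces*, Math. Ann. 313 (1999).

[BPS] F. Bogomolov, A. Pirutka, A. Silberstein, *Families of disjoint divisors on varieties*, Eur. J. Math. 2 (2016).

[C] C. Chin, *Independence of $\ell$ in Lafforgue's theorem*, Adv. Math. 180 (2003).

[CCE] F. Campana, B. Claudon, P. Eyssidieux, *Représentations linéaires des groupes kählériens: factorisations et conjecture de Shafarevich linéaire*, Compos. Math. 151 (2015).

[D1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[D2] P. Deligne, *Finitude de l'extension de $\mathbb Q$ engendrée par des traces de Frobenius, en caractéristique finie*, Mosc. Math. J. 12 (2012).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[DY] Y. Deng, K. Yamanoi, *Reductive Shafarevich conjecture*, with an appendix joint with L. Katzarkov, preprint, 2023.

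[E] P. Eyssidieux, *Sur la convexité holomorphe des revêtements linéaires réductifs d'une variété projective algébrique complexe*, Invent. Math. 156 (2004).

[Ka] N. Katz, *Slope filtration of $F$-crystals*, Astérisque 63 (1979).

[Ke1] K. Kedlaya, *Notes on isocrystals*, J. Number Theory 237 (2022).

[Ke2] K. Kedlaya, *Étale and crystalline companions, II*, arXiv:2008.13053.

[Ko] J. Kollár, *Shafarevich maps and plurigenera of algebraic varieties*, Invent. Math. 113 (1993).

[Kos] T. Koshikawa, *Overconvergent unit-root $F$-isocrystals and isotriviality*, Math. Res. Lett. 24 (2017).

[Kot] R. Kottwitz, *Points on some Shimura varieties over finite fields*, J. Amer. Math. Soc. 5 (1992).

[KR] L. Katzarkov, M. Ramachandran, *On the universal coverings of algebraic surfaces*, Ann. Sci. ÉNS 31 (1998).

[L] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

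[La] K.-W. Lan, *Arithmetic compactifications of PEL-type Shimura varieties*, Princeton Univ. Press, 2013.

[LR] B. Lasell, M. Ramachandran, *Observations on harmonic maps and singular varieties*, Ann. Sci. ÉNS 29 (1996).

[LT] Y. Liu, Y. Tian, *Supersingular locus of Hilbert modular varieties, arithmetic level raising and Selmer groups*, Algebra Number Theory 14 (2020).

[O] F. Oort, *Foliations in moduli spaces of abelian varieties*, J. Amer. Math. Soc. 17 (2004).

[Ts] N. Tsuzuki, *Constancy of Newton polygons of $F$-isocrystals on Abelian varieties and isotriviality of families of curves*, J. Inst. Math. Jussieu 20 (2021).

[TX] Y. Tian, L. Xiao, *On Goren–Oort stratification for quaternionic Shimura varieties*, Compos. Math. 152 (2016).

[Y] K. Yamanoi, *On fundamental groups of algebraic varieties and value distribution theory*, Ann. Inst. Fourier 60 (2010).
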